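\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
{\theorembodyfont{\rmfamily}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
}

\newcommand{\qed}{\hfill\rule{.07in}{.1in}}
\newenvironment{proof}{\vspace{1ex}\noindent{\bf Proof}\hspace{0.5em}}{\qed\vspace{1ex}}
\newenvironment{pfof}[1]{\vspace{1ex}\noindent{\bf Proof of #1}\hspace{0.5em}}{\qed\vspace{1ex}}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\eps}{\epsilon}
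\newcommand{\vp}{\varphi}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ov}{\operatorname{ov}}

\title{Recurrence and Speed of Fall for the\\ Galton Board with Infinite Horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the Galton board with infinite horizon is recurrent at every
energy, and that the depth of the ball converges after rescaling to a power
of a Bessel process. The speed grows like $(t\ln t)^{1/3}$, in contrast to the
rate $t^{1/3}$ obtained by Chernov and Dolgopyat for finite horizon.
The diffusion coefficient is an explicit sum over corridors. Corridors parallel
to the force are allowed, and they count twice.

For balls launched from the top of the board at high speed, we also find the
asymptotic probability of reaching a given depth and, when returning balls are
launched afresh, the limit law of the speed.
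\end{abstract}

\section{Introduction}

Chernov \& Dolgopyat~\cite{CD09a} analysed the Galton board, where a point mass
falls under a constant force through a periodic array of convex pins and is
reflected elastically. They showed that the speed $v(t)$ grows like $t^{1/3}$,
as predicted on physical grounds (see~\cite{KR97}), and they found the limit
law of $t^{-1/3}v(t)$. They also discovered that the ball returns to the top
with probability one. Their results assume a large initial speed and
{\em finite horizon}, so that free straight segments have bounded length.
The second assumption fails whenever the pins are thin. For a square array of
disjoint discs it fails at every radius.

When the horizon is infinite, there are {\em corridors}: maximal open strips
that meet no pin. In the absence of a force, they produce displacements of size
$(t\ln t)^{1/2}$~\cite{Bleher92,SV07} and slow mixing of the
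flow~\cite{BBM19,M09}. In the presence of a force, the results known to us
concern models with a thermostat that keeps the speed
bounded~\cite{CD09b,CD10}; see the survey~\cite{Dettmann14}. For the Galton
board itself, neither recurrence nor the rate of fall seems to have been
established for any table with infinite horizon.

In this paper, we answer both questions. Let $g$ be the acceleration and
$x$ the depth, measured so that $v^2=2gx$. A corridor is described by its
width $d$, the primitive lattice vector $\xi$ along it, and its angle
$\vartheta\in[0,\pi/2]$ with the vertical. Put $w=2$ if $\vartheta=0$ and $w=1$
otherwise. Summing over corridors modulo the lattice, define
\begin{align} \label{eq-D}
\sigma=\sum w\,d^2\,|\xi|\cos^2\vartheta, \qquad D=\frac{\sigma}{2\pi|Q|},
\end{align}
where $|Q|$ is the free area in a fundamental cell. We show that the motion is
always recurrent, and that at large depths $x(t)$ behaves like the diffusion
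with generator $D\,\partial_x(v\ln x\;\partial_x)$. For a ball that is launched
again whenever it comes back to the top, we deduce that
\begin{align} \label{eq-speed}
\frac{v(t)}{(6g^2D\,t\ln t)^{1/3}}\quad\text{converges in law to the density}
\quad \frac{3z\,e^{-z^3}}{\Gamma(2/3)},\ \ z>0.
\end{align}

\begin{rmk}
(i) The force truncates the long flights. At depth $x$, it bends a flight out
of an oblique corridor after a distance of order $x^{1/2}$. In a vertical
corridor the relevant cutoff is of order $x$. The variance of a flight is
proportional to the logarithm of the cutoff, and this explains the weight $w$.
\\[.75ex]
(ii) The recurrence, the diffusion limit and the probability of reaching a given
depth concern the deterministic board. Only~\eqref{eq-speed} involves
relaunching, which takes the place of the reflecting lid in~\cite{CD09a}. We do
not prove~\eqref{eq-speed} for a reflecting lid.
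\\[.75ex]
(iii) We assume that the lattice contains a horizontal vector, so that the pins
stand in rows. We do not study the horizontal coordinate.
\end{rmk}

\begin{example}[Square array of discs]
Take discs of radius $R\in(\sqrt2/4,1/2)$ centred on the unit square lattice.
There are two classes of corridors, each of width $1-2R$. If the force is
along a lattice axis, then
\[
D=\frac{(1-2R)^2}{\pi(1-\pi R^2)}.
\]
Turning the board through $45^\circ$ halves $D$, although the superdiffusion
of the corresponding Lorentz gas without force is isotropic.
\end{example}

Section~\ref{sec-main} contains precise statements and a sketch of the argument.
Hyperbolicity estimates are derived in Section~\ref{sec-hyp} and energy
estimates in Section~\ref{sec-energy}. They are combined in
Section~\ref{sec-fick} to give a form of Fick's law, from which the main
results are deduced in Section~\ref{sec-proofs}.

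\section{Statement of the main results}
\label{sec-main}

\subsection{The board and its collision map}

Let $\Gamma\subset\R^2$ be a lattice containing a nonzero horizontal vector.
The {\em pins} form a $\Gamma$-invariant family of pairwise disjoint compact
convex sets, nonempty and finite modulo $\Gamma$, with $C^3$ boundaries of
positive curvature. We assume that there is at least one corridor. Let
$|\partial Q|$ be the total perimeter of the pins modulo $\Gamma$.

Choose units so that $g=\frac12$ and the depths of the vectors in $\Gamma$ form
the group $\Z$. Then $v=\sqrt x$. The position of the pins relative to the level
$x=0$ is arbitrary, so every energy is covered. We factor out the horizontal
vectors of $\Gamma$, and the ball moves on a cylinder.

Fix a large depth $x_0$. Let $M$ consist of the outgoing velocities at the pins,
together with the velocities at the transparent line $x=x_0$. The flow induces
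an almost everywhere defined map $T:M\to M$. It preserves the measure
$d\mu=v\cos\vp\,dr\,d\vp$, where $r$ is arclength and $\vp$ is the angle with
the normal. Time reversal $\iota$ preserves $\mu$ and conjugates $T$ to
$T^{-1}$. On a pin, $\iota(r,\vp)=(r,-\vp)$.

The {\em row} $X(p)$ of $p\in M$ is the integer part of the depth of the
centroid of its pin. On the transparent line, $X=0$. Write $X_k=X\circ T^k$ and
$\Delta_k=X_{k+1}-X_k$. Let $M_z=\{X=z\}$, with normalised measure $\mu_z$.
Then $\mu(M_z)=2|\partial Q|\sqrt z\,(1+O(1/z))$.

The {\em slab} $[a,b]$ is the set $\Omega=\{a\le X\le b\}$. We say that $p$
{\em crosses} the slab in $k$ steps if $X_0<a$, $X_k>b$ and
$X_1,\dots,X_{k-1}\in[a,b]$. The {\em flux} $F(a,b)$ is the $\mu$-measure of the
set of points that cross. By reversibility, upward crossings have the same
measure.

\subsection{Recurrence and diffusion}

\begin{thm} \label{thm-rec}
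The flux satisfies $F(h,2h)=O(h^{-1/2}\ln h)$, and the flow on the cylinder is
conservative with respect to Liouville measure. In particular, almost every
trajectory returns infinitely often to every neighbourhood of its initial
state.
\end{thm}

From now on, write
\[
\cA f=(\sqrt x\,f')', \qquad t_h=h^{3/2}/\ln h.
\]
When $\sigma>0$, let $Z(s)$ be the diffusion on $[0,\infty)$ with generator
$D\cA$ and instantaneous reflection at $0$. Equivalently,
$(8/(9D))^{1/2}Z^{3/4}$ is a Bessel process of dimension $4/3$.

\begin{thm} \label{thm-diff}
Suppose that $\sigma>0$. Let $\eps>0$, and let $\chi\ge0$ be a nonzero
continuous function with compact support in $(\eps,\infty)$. Start the ball
with law proportional to $\chi(X/h)\,d\mu$.

Then, as $h\to\infty$, the process $s\mapsto x(st_h)/h$ stopped on reaching
$\eps$ converges weakly in $C[0,\infty)$ to $Z$ stopped on reaching $\eps$.
The density of $Z(0)$ is proportional to $\chi(x)\sqrt x$.
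\end{thm}

\subsection{Balls launched from the top}

Fix a row $a$ and regard $\{X<a\}$ as the top of the board. The set
$Y=\{X_0<a\le X_1\}$ has finite measure. To {\em launch} the ball means to start
it with law $\mu(\,\cdot\,|Y)$. The probability that a launched ball passes
below row $h$ before it returns to the top is $F(a,h)/\mu(Y)$. In the
{\em relaunched motion}, the ball is launched at time $0$, and is launched again
independently whenever it arrives in $\{X<a\}$.

\begin{thm} \label{thm-top}
Suppose that $\sigma>0$. There exists $a_0$ such that for each $a\ge a_0$:
\begin{itemize}
\item[(a)] $F(a,h)\sim\frac12\sigma h^{-1/2}\ln h$ as $h\to\infty$.
\item[(b)] For the relaunched motion, $s\mapsto x(st_h)/h$ converges weakly, in
the locally uniform topology, to $Z$ started at $0$.
Moreover,~\eqref{eq-speed} holds.
\end{itemize}
\end{thm}

The only result about billiards that we use without proof is the following.

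\begin{thm}[Sz\'asz \& Varj\'u~\cite{SV07}] \label{thm-SV}
For a periodic array of pins with infinite horizon and no force, the collision
map on the whole plane is ergodic with respect to $\cos\vp\,dr\,d\vp$.
\end{thm}

Consequently its quotients on the cylinder and on the torus are ergodic.

\subsection{Strategy of the proof}

The approach in~\cite{CD09a} compares the board with a thermostatted model and
computes the mean drift of the ball. We do not compute the drift. Instead, we
use the invariance and reversibility of $\mu$.

\vspace{-1ex}
\paragraph{Step 1} We prove distortion and growth estimates in a slab, uniformly
in its position and width. The tools are standard ones for dispersing billiards:
homogeneity strips~\cite{BSC91}, one-step expansion~\cite{Chernov99} and
standard pairs~\cite{CD09a,CM06}. Vertical corridors force us to weight the
growth lemma by the speed.

\vspace{-1ex}
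\paragraph{Step 2} For an almost invariant function $G$ of the future itinerary,
the averages of $G$ over unstable curves nearly form a martingale along orbits.
A quantitative Hopf argument shows that the quadratic variation controls both
the oscillation of these averages within a row and their variation between
rows. The use of such energy bounds is borrowed from the theory of reversible
Markov processes~\cite{GPV88,KV86}.

\vspace{-1ex}
\paragraph{Step 3} We truncate the flights at levels that depend on $h$. The
longest are discarded at a cost controlled by invariance of the measure, as for
the truncated towers in~\cite{M09}. The short ones are negligible by Step~2. The
remaining ones are nearly independent, by an estimate of the type found
in~\cite{CD09b,SV07}. Reversibility then yields Fick's law with
conductivity $\sigma\sqrt x\ln x$.

\vspace{-1ex}
\paragraph{Step 4} Suitable choices of $G$ give the flux bound, the martingale
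problem, and tightness.

\vspace{1ex}
Constants $c,C>0$ and $\gamma,\theta\in(0,1)$ may change from line to line. They
do not depend on the slab. We always assume $a\ge a_0$, where $a_0\gg x_0$ is
increased finitely many times.

\section{Hyperbolicity estimates}
\label{sec-hyp}

A {\em flight} is the arc between consecutive points of $M$. Flights with an
end in $\Omega$ lie at depth at least $x_0$, and only such flights are
considered here. We denote the duration by $\tau$, the initial and final speeds
by $v,v'$, and the angle through which the velocity turns by $\alpha$. The
length is comparable to $\max\{v,v'\}\tau$. Also $|v-v'|\le\tau/2$ and
$v\tau,v'\tau\ge c$. In this section, $o(1)$ denotes a quantity that is
arbitrarily small if $x_0$ and the length $L_0$ below are large enough.

\subsection{Long flights}

\begin{lemma} \label{lem-long}
There exists $L_0$ such that every flight longer than $L_0$ stays within
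distance $o(1)$ of a single corridor. Moreover:
\begin{itemize}
\item[(a)] At a point where the speed is $u$, the flight makes an angle
$O(1/(u\tau))$ with the corridor.
\item[(b)] At an endpoint on a pin where the speed is $u$, we have
$\cos\vp\le C(u\tau)^{-1/2}$.
\item[(c)] Unless the corridor is vertical, $\tau\le C$.
\end{itemize}
\end{lemma}

\begin{proof}
The curvature of a flight is at most $1/(2x_0)$. A limit of longer and longer
flights with $x_0\to\infty$ contains a half-line that misses the interiors of
the pins. Such a half-line has one of finitely many rational directions. It lies
in a closed corridor, where for the moment we allow width zero. Hence a long
flight is everywhere $C^1$ close to a line in a closed corridor. By continuity,
the corridor is the same throughout.

The signed distance $y(t)$ to one of its walls is a bounded quadratic polynomial
on $[0,\tau]$. So $|\dot y|\le C/\tau$ and $|\ddot y|\le C/\tau^2$, which gives
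(a) and (c). Each wall touches pins along a periodic sequence of points, and
abreast of these points the flight is on the inner side of the wall. This rules
out width zero. Together with (a), it shows that an endpoint lies at most
$C/(u\tau)$ outside a wall. The endpoint is therefore within $C(u\tau)^{-1/2}$
of a point where its pin touches the wall, and (b) follows.
\end{proof}

Since $|\Delta_0|\le C(v\tau+\tau^2)$, we obtain on $M_z$ that
\begin{align} \label{eq-tail}
\mu_z(v\tau>B)\le CB^{-2}, \qquad\text{and}\qquad
v\tau\ge c\min\{|\Delta_0|,z\}.
\end{align}
With $v_*=\min\{v,v'\}$, the lemma also gives
$|\alpha|\le C\min\{\tau/v_*,1/(v_*\tau)\}$. Hence
\begin{align} \label{eq-alpha}
|\alpha|\max\{v,v'\}/v_*=o(1).
\end{align}

\subsection{Expansion and distortion}

For an infinitesimal variation of a flight, let $y$ be the normal displacement
and $\omega$ the change in direction, both measured on the normal line. Set
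\[
\bar\tau=\tau\cos\alpha,\qquad A=\cos\alpha-\frac{v'}{v}\sin^2\alpha,\qquad
A'=\cos\alpha-\frac{v}{v'}\sin^2\alpha.
\]
Varying only the initial direction gives $y'=\bar\tau v\omega$ and
$v'\omega'=A'v\omega$. (The second term in $A'$ comes from sliding back to the
normal line.) Time reversal and preservation of $v\,dy\wedge d\omega$ determine
the other coefficients:
\begin{align} \label{eq-flight}
y'=Ay+\bar\tau v\omega, \qquad v'\omega'=(A'y'-y)/\bar\tau .
\end{align}
By~\eqref{eq-alpha}, $A,A'=1+o(1)$. At the two pins,
\[
y=\cos\vp\,dr,\quad \omega=\kappa^+dr+d\vp,\qquad
y'=-\cos\vp'\,dr',\quad \omega'=\kappa^-dr'-d\vp'.
\]
Here $\kappa^+$ and $\kappa^-$ are the curvatures of the pins, up to Lipschitz
terms of order $1/x$ due to the curvature of the flight. For a vector of slope
$s=d\vp/dr\ge0$, put $K=A\cos\vp+\bar\tau v(\kappa^++s)$. Then
\begin{align} \label{eq-slope}
\Bigl|\frac{dr'}{dr}\Bigr|=\frac{K}{\cos\vp'}, \qquad
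s'=\kappa^-+\frac{\cos\vp'}{\bar\tau v'}\Bigl(A'-\frac{\cos\vp}{K}\Bigr).
\end{align}
So nondecreasing vectors are mapped to vectors with slope in a fixed interval
$[c_0,C_0]\subset(0,\infty)$. We take this interval to contain the curvatures of
the pins.

We measure nondecreasing vectors by $|\kappa^+dr+d\vp|$, which is equivalent to
the Euclidean norm. By~\eqref{eq-flight}, the expansion factor $J$ is at least
$cv\tau/\cos\vp'+(1-o(1))v/v'$. Also $|v/v'-1|\le o(1)v\tau$. Hence there is
$\Lambda>1$ with
\begin{align} \label{eq-expand}
J\ge\Lambda, \qquad \frac{v'}{v}J\ge\Lambda+\frac{c\,v'\tau}{\cos\vp'}.
\end{align}
By reversibility, $T^{-1}$ preserves and expands nonincreasing vectors.

Divide each pin into the {\em strips} $(k+1)^{-2}<\pm\vp+\frac\pi2<k^{-2}$,
$k\ge k_0$, and one central strip. The integer $k_0$ is chosen in
Lemma~\ref{lem-one}. A {\em u-curve} is a $C^1$ curve in one strip with slope in
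$[c_0,C_0]$. Its length $|W|$ is bounded.

\begin{lemma} \label{lem-dist}
Let $p_i,\tilde p_i$ be orbit segments in $\Omega$ that visit the same pins in
the plane and the same strips. Suppose that they carry vectors with slopes
$s_i,\tilde s_i\in[c_0,C_0]$, and write $j_i=|dr_{i+1}/dr_i|$. Then
\[
|s_k-\tilde s_k|+|\ln j_k-\ln\tilde j_k|\le C\Lambda^{-k}|s_0-\tilde s_0|
+C\sum_{i\le k+1}\Lambda^{i-k}|p_i-\tilde p_i|^{1/3}.
\]
For the slopes alone, the term $i=k+1$ may be omitted.
\end{lemma}

\begin{proof}
On the strips, $\ln\cos\vp$ is uniformly H\"older with exponent $1/3$. The
quantities $\alpha$, $\kappa^\pm$, $\ln v$, $\ln v'$ are uniformly Lipschitz in
the two endpoints of the flight. So are $A$ and $A'$, by~\eqref{eq-alpha}. So is
$\ln\bar\tau$, because the chord of the flight equals $\tau$ times the mean of
the two velocity vectors. By~\eqref{eq-slope},
\[
\frac{\partial s'}{\partial s}=\frac{v\cos\vp}{v'K}\cdot\frac{\cos\vp'}{K}.
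\]
Decreasing $\Lambda>1$ if necessary, both the first factor and $\cos\vp/K$ are
at most $\Lambda^{-1}$, and $K\ge c$. Hence a product of $n$ consecutive
derivatives is $O(\Lambda^{-n})$. The estimate for the slopes follows by
induction, and then the estimate for $j_k$ from~\eqref{eq-slope}.
\end{proof}

\subsection{Growth of u-curves}

Let $S\subset\Omega$ be the closure of the set of points that lie on a strip
boundary or whose flight ends in a tangency. On each component of
$\Omega\setminus S$, either $T$ is a $C^2$ diffeomorphism into one pin of
$\Omega$, or all points leave the slab on the same side. Write
$\delta(p)=\dist(p,S)$.

\begin{prop} \label{prop-nbhd}
On any u-curve $W$, the set $\{v\tau>B\}$ has length $O(1/B)$ and the set
$\{\delta<s\}$ has length $O(s^\gamma)$.
\end{prop}

\begin{proof}
The direction of the flight varies monotonically along $W$ with derivative at
least $c$. So the first claim follows from Lemma~\ref{lem-long}(a).

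For the second, let $B$ be a small power of $1/s$. The part of $W$ where
$\cos\vp\le CB^{-1/2}$ has length $O(B^{-1/2})$. By Lemma~\ref{lem-long}(b), the
remaining part of $S$ consists of $O(B)$ strip boundaries and of tangencies with
$v\tau\le B$, which involve $O(B^4)$ pins. Near a tangency, consider the signed
distance from the parabola to the pin concerned. It is smooth on a ball of
radius $B^{-C}$, with gradient $O(B^C)$. By~\eqref{eq-flight}, its derivative
along $W$ is at least $c$ in modulus. Cutting $W$ into arcs of length $B^{-C}$,
we obtain the bound $O(B^{-1/2}+B^{C'}s)$.
\end{proof}

The curves on which the incoming direction is constant are called {\em flat}.
They foliate each pin and have slope equal to its curvature. The conditional
densities of $\mu$ on them are proportional to $v\cos\vp\,dr$.

The {\em pieces} of $TW$ are obtained by removing $S$ from $W$, discarding the
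components that leave $\Omega$, and cutting the images at the strip boundaries.
Pieces of $T^kW$ are defined inductively. A {\em standard pair} is an arc of a
flat curve within one strip of $\Omega$, or a piece of an iterate of such an
arc. It carries the probability measure $\PP_W$ inherited from the conditional
density. By Lemma~\ref{lem-dist} and~\eqref{eq-expand}, the slope and the
logarithm of the density are uniformly H\"older on standard pairs.

For $p\in W$, let $W_k$ be the piece containing $T^kp$. In the rest of this
section, events and expectations at time $k$ are restricted to orbits that stay
in $\Omega$ up to time $k$.

\begin{lemma} \label{lem-one}
If $W$ is a standard pair in row $z$, then
\[
\E_W\bigl[(z/X_1)^{1/2}\,|W_1|^{-1}\bigr]\le\theta|W|^{-1}+C.
\]
\end{lemma}

\begin{proof}
Subdividing $W$ can only increase the left-hand side. So it suffices to prove
the bound $\theta|W|^{-1}$ when $|W|\le\delta_0$, with $\delta_0$ small. The
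density is then nearly constant, and $v'/v$ is close to $(X_1/z)^{1/2}$. Hence
it is enough to bound the sum over pieces of $\sup v/(v'J)$ by a constant less
than $1$. Fix a large number $B$.

First consider a pin at distance greater than $B$. The points of $W$ whose
flights end on it form an arc. Indeed, given two such flights, the parabolas
from intermediate points of $W$ lie between them. (They satisfy the same bounds
on $\alpha$, so $y'$ has constant sign by~\eqref{eq-flight}.) Another pin that
met the region between the two flights would be contained in it, which is
impossible since the region is close to a corridor. So each strip of this pin
contains at most one piece. By Lemma~\ref{lem-long}(b) and~\eqref{eq-expand},
these pieces contribute $O((v'\tau)^{-5/4})$.

There are $O(1)$ such pins per unit length of flight. The length is comparable
to $v'\tau$ unless the flight rises to a row $z'<z/2$, and in that case
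$v'\tau\ge c(zz')^{1/2}$. So the total contribution of distant pins is
$O(B^{-1/4}+z^{-1/4})$.

Next consider the $O(B^2)$ nearer pins. For $\delta_0$ small, each is met by the
parabolas from all of $W$, from none of $W$, or from an arc containing an
endpoint of $W$. So again each strip contains at most one piece. The noncentral
strips contribute $O(B^2/k_0)$. If some flight ends in a central strip, then
all the parabolas meet that pin, and they meet earlier pins only at nearly
grazing angles. Hence at most one of these pieces is central, and it
contributes at most $\Lambda^{-1}$.

Now choose $B$, $a_0$, $k_0$ and $\delta_0$, in that order.
\end{proof}

\begin{prop} \label{prop-growth}
Let $W$ be a standard pair in row $z$, and let $N_k$ be the event that
$X_0,\dots,X_k\in[z/2,2z]$. For $k\ge0$, $s\le1$ and $1\le B,B'\le z$,
\begin{itemize}
\item[(a)] $\E_W[|W_k|^{-1};N_k]\le C(\theta^k|W|^{-1}+1)$,
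\item[(b)] $\PP_W(\delta\circ T^k<s\Lambda^{-k/4})\le Cs^\gamma\theta^k|W|^{-1}$,
\item[(c)] $\mu_z(\delta\circ T^k<s\Lambda^{-k/4})\le Cs^\gamma\theta^k$,
\item[(d)] $\mu_z(|\Delta_{-1}|\ge B,\ |\Delta_k|\ge B',\ N_k)\le CB^{-5/4}/B'$.
\end{itemize}
\end{prop}

\begin{proof}
Let $Z_k=\E_W[(z/X_k)^{1/2}|W_k|^{-1}]$ and $Q_k=\E_W[(z/X_k)^{1/2}]$. By
Lemma~\ref{lem-one}, $Z_{k+1}\le\theta Z_k+CQ_k$. The same holds after
restriction to $N_{k+1}$ and $N_k$, and then $Q_k\le2$. This proves (a).

For (b), note that
$(X_k/X_{k+1})^{1/2}\le1+Ca^{-1/2}\min\{\tau\circ T^k,X_k^{1/2}\}$.
By Proposition~\ref{prop-nbhd}, this minimum has mean $O(|W_k|^{-1})$ on $W_k$.
So $Q_{k+1}\le Q_k+Ca^{-1/2}Z_k$. Given $\eps>0$, the two recursions imply that
$Z_k\le Ce^{\eps k}|W|^{-1}$ once $a_0$ is large enough.

If $X_k>B^2z$ with $B\ge2$, then one of the first $k$ flights has duration at
least $cB\sqrt z/k$. By Proposition~\ref{prop-nbhd}, the probability of this is
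at most $CkB^{-1}\sum_{i<k}Z_i$. Therefore
\[
\PP_W(\delta\circ T^k<s)\le C(k^2B^{-1}+Bs^\gamma)e^{\eps k}|W|^{-1}.
\]
Take $B=2s^{-\gamma/2}$, replace $s$ by $s\Lambda^{-k/4}$, and choose $\eps$
small. This gives (b).

Strip number $i$ has $\mu_z$-measure $O(i^{-5})$, and the flat arcs across it
have length of order $i^{-3}$. So $|W|^{-1}$ is $\mu_z$-integrable over flat
arcs, and (c) follows from (b).

By Lemma~\ref{lem-long} and~\eqref{eq-tail} in reversed time,
$\{|\Delta_{-1}|\ge B\}$ is covered by the flat arcs whose direction is within
$C/B$ of a corridor direction and which lie in strips $i\ge cB^{1/4}$. (We may
assume that $B$ is large.) The integral of $|W|^{-1}$ over these arcs is
$O(B^{-5/4})$. Now (d) follows from (a), \eqref{eq-tail} and
Proposition~\ref{prop-nbhd}.
\end{proof}

\section{Energy estimates}
\label{sec-energy}

\subsection{Admissible functions}

\begin{defn}
Let $\lambda\in(0,2]$. A function $G:M\to[-1,1]$ is {\em admissible} for the
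slab $[a,b]$ if:
\begin{itemize}
\item[(1)] $G$ is constant on $\{X<a\}$ and on $\{X>b\}$.
\item[(2)] $|G\circ T-G|\le\lambda$ on $\Omega$.
\item[(3)] There is $n\ge1$ with the following property. For $p\in\Omega$, let
$m(p)$ be the largest $m\le n$ with $p,\dots,T^mp\in\Omega$. Then $G(p)$ is
determined by $X_0,\dots,X_m$ and by whether $X_{m+1}$ is above, in, or below
the slab.
\end{itemize}
The {\em energy} of $G$ is
\[
\cE=\lambda\mu(\Omega)+\int_{M\setminus\Omega}|G\circ T-G|^2\,d\mu.
\]
\end{defn}

Fix such a $G$. No constant below depends on $G$ or $n$.

On a standard pair $W$, let $\cF_k$ be the $\sigma$-algebra whose atoms are the
preimages of the pieces of $T^kW$ and the single points that have left $\Omega$
by time $k$. Define
\[
V(W)=\E_WG,\qquad d_k=\E_W[G|\cF_{k+1}]-\E_W[G|\cF_k],\qquad
e(W)=\sum_{k\ge0}\theta^k\,\E_Wd_k^2,
\]
where $\theta<1$ is close enough to $1$ for the proof of Lemma~\ref{lem-ov}.
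Note that $d_k=0$ for $k>n$.

To obtain a stationary decomposition of $\mu$ into standard pairs, we attach a
clock. Choose an integer $N_0\ge\lambda^{-1}+b^{10}$. Let
$\hat M=M\times\Z/N_0\Z$ and $\hat T(p,i)=(Tp,i+1)$. Let $\hat\mu$ be the
product of $\mu$ with the uniform probability, and define $\hat\Omega$,
$\hat M_z$, $\hat\mu_z$ similarly.

Call $(p,i)\in\hat\Omega$ {\em new} if $i=0$ or $T^{-1}p\notin\Omega$. Partition
the new points into the arcs obtained from the flat curves by removing
$\iota S$. Every $\hat p\in\hat\Omega$ has a most recent new point in its past.
Let $W(\hat p)$ be the piece containing $p$ of the corresponding iterate of that
point's arc. By invariance, the conditional measures of $\hat\mu$ for this
partition are the measures $\PP_W$. Define $V(\hat p)=V(W(\hat p))$ and
$e(\hat p)=e(W(\hat p))$ on $\hat\Omega$. Elsewhere, put $V=G$ and $e=0$.

Each endpoint of $W(\hat p)$ originates in a point of $\iota S$. So if $p$ is
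within $s$ of an endpoint, then $\delta(\iota T^{-k}p)\le C\Lambda^{-k}s$ for
some $k\ge0$ with $T^{-k}p,\dots,p\in\Omega$. By
Proposition~\ref{prop-growth}(c) and reversibility,
\begin{align} \label{eq-ends}
\hat\mu_z\bigl(\dist(p,\partial W(\hat p))<s\bigr)\le Cs^\gamma .
\end{align}

\begin{lemma} \label{lem-energy}
$\int\bigl(e+|V\circ\hat T-V|^2\bigr)\,d\hat\mu\le C\cE$.
\end{lemma}

\begin{proof}
On $\hat\Omega$, unless the clock is about to be reset,
$\E_W[G|\cF_1]=V\circ\hat T+O(\lambda)$. The exceptional set has measure at most
$\lambda\mu(\Omega)$. By orthogonality,
\begin{align*}
\int_{\hat\Omega}d_0^2\,d\hat\mu
&=\int_{\hat\Omega}|G-V|^2\,d\hat\mu
-\int_{\hat\Omega}|G-V|^2\circ\hat T\,d\hat\mu+O(\lambda\mu(\Omega))\\
&=\int_{\hat\Omega\setminus\hat T\hat\Omega}|G-V|^2\,d\hat\mu
+O(\lambda\mu(\Omega)).
\end{align*}
On $\hat\Omega\setminus\hat T\hat\Omega$, the function $G\circ T^{-1}$ is
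constant on partition elements. So on this set, the integrals of $|G-V|^2$ and
of $|V-G\circ T^{-1}|^2$ add up to that of $|G-G\circ T^{-1}|^2$, which is at
most $\cE$. This bounds the integrals of $d_0^2$ and of $|V\circ\hat T-V|^2$.

Finally, $d_k=0$ on orbits that have left by time $k$. On the others,
$d_k=d_0\circ\hat T^k+O(k\lambda)$ unless the clock is reset in the meantime.
Hence $\int d_k^2\,d\hat\mu\le C(k+1)^2\cE$.
\end{proof}

\subsection{Comparison of two standard pairs}

\begin{lemma} \label{lem-ov}
One can assign to any standard pairs $W,W'$ an overlap $\ov(W,W')\in[0,C]$ so
that, for each small $s>0$, the following hold with some $c_s>0$.
\begin{itemize}
\item[(a)] If $|W|,|W'|\ge s$, then
$c_s\ov(W,W')\,|V(W)-V(W')|\le e(W)^{1/2}+e(W')^{1/2}$.
\item[(b)] For $z\in[a,b]$, there is a set of $\hat\mu_z$-measure at least
$1-Cs^\gamma$ on which $|W(\hat p)|\ge s$, and such that
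$\ov(W(\hat p),W(\hat p'))\ge c_s$ for any two of its points with
$|p-p'|\le cs$.
\item[(c)] If $W$ lies in row $z$ and $|W|\ge s$, then the set of $\hat p$ with
$|W(\hat p)|\ge c_s$ and $\ov(W,W(\hat p))\ge c_s$ has $\hat\mu_z$-measure at
least $c_s$.
\end{itemize}
\end{lemma}

\begin{proof}
For $p\in\Omega$, put $m=m(p)$ and
$\rho(p)=\min_{k\le m}\Lambda^{k/2}\delta(T^kp)$. The {\em fibre} of $p$ is the
component containing $p$ of the level set of $r\circ T^m$, within the set where
the iterates up to time $m$ avoid $S$. The function $G$ is constant on fibres.
The $m$-th image of a fibre is vertical. So its iterates up to time $m$ are
nonincreasing curves, and $T^k$ contracts it by a factor $O(\Lambda^{-k})$.
Hence the fibre extends at least $c\rho(p)$ on each side of $p$, and $\rho$ is
uniformly Lipschitz along it.

Fix a large constant $C_1$. If the fibre of $p\in W$ meets $W'$ at a point $p'$,
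set
\[
f(p)=\min\bigl\{(\rho(p)-C_1|p-p'|)^+,\ \dist(p,\partial W),\
\dist(p',\partial W')\bigr\}.
\]
Otherwise set $f(p)=0$. Where $f>0$, the map $p\mapsto p'$ is well defined and
injective, and $\rho(p')\ge\rho(p)/2$. Its Jacobian in the coordinate $r$ is
$\prod_{k<m}j_k(p)/j_k(p')$, which is bounded above and below by
Lemma~\ref{lem-dist}. So it carries $f\,\PP_W$ to a measure $f'\,\PP_{W'}$. If
$|W|,|W'|\ge s$, then $f'(p')$ is comparable to $f(p)$, with constants depending
on $s$. Define $\ov(W,W')=\E_Wf=\E_{W'}f'$.

\vspace{1ex}
\noindent(a) We claim that, for a fixed $\theta_0<1$ and all $N\le n+1$,
\begin{align} \label{eq-claim}
\E_W\bigl|f-\E_W[f|\cF_N]\bigr|+\E_{W'}\bigl|f'-\E_{W'}[f'|\cF_N]\bigr|
\le C_s\theta_0^N.
\end{align}
Granting this, $\E_W[f(G-V(W))]=\sum_N\E_W[(f-\E_W[f|\cF_N])d_N]$ is bounded by
$C_se(W)^{1/2}$, provided $\theta\ge\theta_0^{1/2}$. The same holds on $W'$.
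Since $\E_W[fG]=\E_{W'}[f'G]$, part (a) follows.

To prove the claim, let $N$ be large. By Proposition~\ref{prop-growth}(b), we
may disregard points with $\delta(T^kp)<\Lambda^{-k/4}$ for some
$k\in[N/2,m]$. It suffices to compare the weights of two remaining points
$p_1,p_2$ in the same atom of $\cF_N$. We take them on $W$; the argument on $W'$
is the same. We may suppose that $f(p_1)\ge\Lambda^{-N/8}$, since otherwise, by
symmetry, both weights are exponentially small.

We have $|T^kp_1-T^kp_2|\le C\Lambda^{k-N}$ for $k\le N$. The minima defining
$\rho(p_1)$ and $\rho(p_2)$ are attained at times $k<N/2$, so they differ by
$O(\Lambda^{-N/4})$. Also $\rho(p_1)\ge C_1|p_1-p_1'|+\Lambda^{-N/8}$. Hence the
fibre of $p_2$ is long enough to meet $W'$, prolonged by its tangents at the two
ends, at a point $p_2'$ with $|p_2-p_2'|\le C(|p_1-p_1'|+\Lambda^{-N})$. For
$k\le N/2$, it follows that
\[
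|T^kp_1'-T^kp_2'|\le C\Lambda^{-k}|p_1-p_1'|+C\Lambda^{k-N}.
\]
This is a small fraction of $\delta(T^kp_1')\ge\frac12\Lambda^{-k/2}\rho(p_1)$.
By induction on $k$, the arc from $p_1'$ to $p_2'$ is not cut up to time $N/2$.
Its length at that time is $O(\Lambda^{-N/2})$. Pulling back,
\[
|T^kp_1'-T^kp_2'|\le C\Lambda^{k-N}\quad\text{for $k\le N/2$}.
\]
In particular, $p_2'\in W'$ and $|f(p_1)-f(p_2)|\le C\Lambda^{-N/4}$.

The two Jacobians are also exponentially close in $N$, by Lemma~\ref{lem-dist}.
For the factors with $k<N/2-1$, compare $p_1$ with $p_2$ and $p_1'$ with $p_2'$.
For the other factors, compare $p_1$ with $p_1'$ and $p_2$ with $p_2'$. As the
densities are H\"older, this proves~\eqref{eq-claim}.

\vspace{1ex}
\noindent(b) Take the points $\hat p$ such that
$\dist(p,\partial W(\hat p))\ge s$, and $\rho\ge s$ on at least half of the arc
of $W(\hat p)$ of radius $cs$ about $p$. By~\eqref{eq-ends},
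Proposition~\ref{prop-growth}(c) and Markov's inequality along the curves, the
complement has measure $O(s^\gamma)$. For two such points at distance at most
$cs$, with $c$ small, we have $f\ge s/2$ on a set of length at least $cs$.

\vspace{1ex}
\noindent(c) By Proposition~\ref{prop-growth}(b), there is $s_1=s_1(s)$ such
that $\rho\ge s_1$ and $\dist(\,\cdot\,,\partial W)\ge s_1$ on half of $W$. Let
$U$ be the union of the fibre arcs of radius $cs_1$ about these points. Small
vertical translates of $W$ meet all these arcs, with bounded Jacobian. So
$\mu_z(U)\ge c_s$ by Fubini's theorem. By~\eqref{eq-ends}, at least half of $U$
is at distance at least $s_2=s_2(s)$ from the ends of its own partition element.
At those points, $f'$ is bounded below for the pair $W$, $W(\hat p)$. Hence the
integral of $\ov(W,W(\hat p))$ over $\{|W(\hat p)|\ge s_2\}$ is bounded below,
and (c) follows.
\end{proof}

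\subsection{Comparison of neighbouring rows}

Fix $\delta_1>0$ so small that $\hat\mu_z(|W|\ge\delta_1)\ge\frac12$, and that
$\PP_W(|W_k|<\delta_1,N_k)\le\frac18$ whenever $\theta^k\le|W|$. This is possible
by~\eqref{eq-ends} and Proposition~\ref{prop-growth}(a). Call a standard pair
{\em large} if $|W|\ge\delta_1$. Define
\[
\bar e(z)=\int\bigl(e+|V\circ\hat T-V|^2\bigr)\,d\hat\mu_z .
\]

\begin{lemma} \label{lem-rows}
There exists $R$ such that, for $a_0$ large enough, any large standard pairs
$W,W'$ in rows $z,z'$ with $|z-z'|\le1$ satisfy
\[
|V(W)-V(W')|^2\le C\Bigl(e(W)+e(W')+\sum_{|y-z|\le R}\bar e(y)\Bigr).
\]
This remains true if $z'$ is outside the slab, with $V(W')$ read as the value of
$G$ on $M_{z'}$ and $e(W')$ as $0$.
\end{lemma}

\begin{proof}
Otherwise, for each $j$ there is a counterexample with $R=C=j$ and $a\ge j^2$.
The slab, the function $G$ and the clock all depend on $j$. Let
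$q_j=|V(W^j)-V(W'^j)|>0$ and
\[
w_j=\min\{1,|V-V(W^j)|/q_j\}.
\]
Translate row $z_j$ to row $0$ by a lattice vector, and divide $\mu$ by
$\sqrt{z_j}$. Then $\mu$ converges locally to $\cos\vp\,dr\,d\vp$. The map $T$
converges almost everywhere to the collision map $T_0$ without force on the
cylinder. On each fixed row, $\bar e/q_j^2\to0$.

Fix a row and $s>0$. By Lemma~\ref{lem-ov}(a,b), $w_j$ is within
$O(s^\gamma)+o(1)$ in $L^1$ of its average over the clock and over a fixed grid
of mesh $cs/2$. (Outside the slab, $w_j$ is constant on rows.) Hence a
subsequence converges in $L^1$ on each row to a function $w$ independent of the
clock. Moreover, $w_j\circ\hat T-w_j\to0$ in $L^1$ on each row. Approximating
$w$ by continuous functions and using the invariance of $\mu$, we obtain
$w\circ T_0=w$. By Theorem~\ref{thm-SV}, $w$ is constant.

Apply Lemma~\ref{lem-ov}(a,c) to $W^j$. It shows that $w_j\to0$ in mean on sets
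of measure bounded below, so $w=0$. The same argument for $W'^j$ gives $w=1$.
(This is immediate if $z'$ is outside the slab.) We have reached a
contradiction.
\end{proof}

For $z\in[a,b]$, let $u(z)$ be the $\hat\mu$-average of $V$ over the large
elements in $\hat M_z$. For other $z$, let $u(z)$ be the value of $G$. Write
$\nabla u(z)=u(z+1)-u(z)$. Averaging Lemma~\ref{lem-rows} over $W,W'$ and using
Lemma~\ref{lem-energy} gives:

\begin{cor} \label{cor-grad}
$\displaystyle\sum_{z\ge1}\sqrt z\,|\nabla u(z)|^2+\int_{\hat\Omega\cap\{|W|\ge\delta_1\}}
|V-u(X)|^2\,d\hat\mu\le C\cE$. \qed
\end{cor}

\section{Truncation of the flights and Fick's law}
\label{sec-fick}

Let $f$ be a smooth function on $\R$ whose derivative is supported in a compact
interval $I\subset(0,\infty)$. Let $0<\eta\le\frac1{10}\min I$, and let $\cR_i$
be the set of rows within distance $i\eta h$ of $hI$. We assume that $h$ is
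large and $\cR_4\subset[a,b]$. In this section, constants may depend on $f$ and
$\eta$. Write
\[
\psi(z)=f(z/h),\qquad \partial\psi=\psi(X_0)-\psi(X_{-1}),\qquad
\cE_h=\cE+h^{-1/2}.
\]

\begin{thm} \label{thm-fick}
Let $G$ be admissible and put $\bar G(z)=\int G\,d\mu_z$. Then
\[
\int G\,\partial\psi\,d\mu=-\frac{\sigma\ln h}{h^{3/2}}\sum_z\bar G(z)\,
\cA f(z/h)+O\bigl(h^{-1/4}\cE_h^{1/2}(\ln\ln h)^2\bigr).
\]
\end{thm}

We need two lemmas. The first produces the constant $\sigma$.

\begin{lemma} \label{lem-sigma}
For $j\in\cR_1$, let $U_j=\{X_0\le j<X_1,\ \Delta_0\le\eta h\}$. Then
\[
\int_{U_j}\Delta_0\,d\mu=\sigma\sqrt j\,\ln h+O(\sqrt h), \qquad
\int_{U_j}\Delta_0^2\,d\mu=O(h^{3/2}).
\]
\end{lemma}

\begin{proof}
The second estimate follows from~\eqref{eq-tail}. In the first, flights with
bounded $\Delta_0$ contribute $O(\sqrt h)$. These include the flights along
horizontal corridors.

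Every other class of corridors has $|\xi|\cos\vartheta$ representatives on the
cylinder. Fix one. A long flight enters it through one of the two walls, within
bounded distance of its starting point. Let $s$ be the position of entry along
the wall and $\beta$ the angle of entry. By invariance,
$d\mu=v\sin\beta\,d\beta\,ds$.

Set $\ell=h^{w/2}$. The curvature of the flight is $O(1/h)$ if the corridor is
oblique, and $O(\beta/h)$ if it is vertical. Suppose that $C/\ell\le\beta\le c$.
Then the parabola traverses the corridor, and it meets pins within bounded
distance of entering and of leaving. Up to factors
$1+O(\beta+(\beta\ell)^{-1})$, we have $\Delta_0=d\cos\vartheta/\beta$, the set
of $s$ for which the flight belongs to $U_j$ has length $d/\beta$, and
$v=\sqrt j$. So these flights contribute
\[
2\sqrt j\,d^2\cos\vartheta\int_{C/\ell}^c
\bigl(1+O(\beta+(\beta\ell)^{-1})\bigr)\frac{d\beta}{\beta}
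=w\sqrt j\,d^2\cos\vartheta\,\ln h+O(\sqrt h).
\]
For $\beta<C/\ell$, both $\Delta_0$ and the range of $s$ are $O(\ell)$, by
Lemma~\ref{lem-long}(c) or by the restriction $\Delta_0\le\eta h$. So these
flights contribute $O(\sqrt h)$. Now sum over the corridors.
\end{proof}

For $z\in\cR_3$, let $u^*(z)$ be the maximum of $|u(y)-u(z)|/|y-z|$ over
$y\in\cR_3\setminus\{z\}$. The Hardy--Littlewood inequality and
Corollary~\ref{cor-grad} give
\begin{align} \label{eq-max}
\sum_{z\in\cR_3}\sqrt z\,u^*(z)^2\le C\cE.
\end{align}

\begin{lemma} \label{lem-poinc}
For $1\le k\le C\ln h$,
\[
\int_{\{X\in\cR_2,\ |W|\ge e^{-k}\}}|V-u(X)|^2\,d\hat\mu\le Ck^3\cE_h,
\qquad
\int_{\{X\in\cR_2\}}|V-u(X)|^2\,d\hat\mu\le C(\ln h)^3\cE_h.
\]
\end{lemma}

\begin{proof}
Choose $m=O(k)$ with $\theta^m\le e^{-k}$. Say that a point with $X\in\cR_2$
{\em escapes} if $|\Delta_i|>\eta h/m$ for some $i<m$. By~\eqref{eq-tail} and
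invariance, the escaping points have measure $O(m^3h^{-1/2})$. Discard the
elements $W$ on which escape has probability at least $\frac14$, and those
whose clock is reset within $m$ steps. Their total measure is $O(k^3\cE_h)$.

Let $W$ be a remaining element with $|W|\ge e^{-k}$, and let $B=Ce^{2k}$. By
Propositions~\ref{prop-nbhd} and~\ref{prop-growth}(a), with $\PP_W$-probability
at least $\frac12$ there is no escape, $W_m$ is large, and $|\Delta_i|\le B$ for
all $i<m$. On this event,
\[
|V-u(X)|\le\sum_{i<m}\bigl(|V\circ\hat T-V|\circ\hat T^i+u^*(X_i)|\Delta_i|\bigr)
+|V-u(X)|\circ\hat T^m.
\]
The left-hand side is constant on $W$. Square, average over the event, and
integrate over $W$. By~\eqref{eq-tail}, the second moment of $\Delta_0$
restricted to $|\Delta_0|\le\min\{B,\eta h\}$ is $O(k)$ on each row. So
Lemma~\ref{lem-energy}, Corollary~\ref{cor-grad} and~\eqref{eq-max} give the
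bound $O(m^2k\cE)$. This proves the first estimate. For the second, take
$k=C\ln h$ and use~\eqref{eq-ends}.
\end{proof}

\begin{pfof}{Theorem~\ref{thm-fick}}
Let $L=(\ln h)^{40}$. Write $\partial\psi=\Theta^s+\Theta+\Theta^b$, where the
three terms are the restrictions to
\[
|\Delta_{-1}|\le L,\qquad L<|\Delta_{-1}|\le\eta h,\qquad |\Delta_{-1}|>\eta h.
\]
Call a quantity {\em negligible} if it is bounded by the error term in the
theorem. This includes anything of order $h^{-1/2}$.

\vspace{-1ex}
\paragraph{The longest flights.} A flight with $\Theta^b\ne0$ spans a depth
interval of length $\eta h/2$ within $\cR_1$. By Lemma~\ref{lem-long}, it
crosses one of boundedly many horizontal lines at depth of order $h$, at an
angle $O(1/h)$ from the vertical. These flights have measure $O(h^{-1/2})$, so
$\int G\Theta^b\,d\mu$ is negligible.

\vspace{-1ex}
\paragraph{Short flights.} Since $\Theta^s$ is constant on partition elements,
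\[
\int(G-u(X))\Theta^s\,d\mu=\int(V-u(X))\Theta^s\,d\hat\mu.
\]
By~\eqref{eq-tail}, $\|\Theta^s\|_2^2\le Ch^{-1/2}\ln L$. Take $k=C\ln L$ with
$C$ large. By~\eqref{eq-ends}, the integral of $|\Theta^s|^2$ over
$\{|W|<e^{-k}\}$ is $O(h^{-1/2}(\ln h)^{-3})$. Apply the first estimate in
Lemma~\ref{lem-poinc} on $\{|W|\ge e^{-k}\}$, and the second on its complement.
The Cauchy--Schwarz inequality shows that the integral is negligible.

\vspace{-1ex}
\paragraph{Intermediate flights.} Here we gain by averaging in time. Let
$N=\lceil(\ln h)^4\rceil$, and let $U^k$ be the event that
$|\Delta_i|\le\eta h/N$ for $0\le i<k$. Note that $\Theta$ is supported in
$\{X\in\cR_1\}$ and that $|\Theta|\le C|\Delta_{-1}|/h$. Summing
Proposition~\ref{prop-growth}(d) over dyadic $B$ and $B'$, we obtain for
$i<k\le N$ that
\begin{align} \label{eq-double}
\int_{U^k}|\Theta||\Delta_i|\,d\mu_z\le\frac{C\ln h}{hL^{1/4}}, \qquad
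\int_{M\setminus U^k}|\Theta|\,d\mu\le\frac{CN^2}{h^{1/2}L^{1/4}}\le Ch^{-1/2}.
\end{align}

Put $\Theta_k=(\Theta1_{U^k})\circ T^{-k}$ for $0\le k<N$. Replacing $\Theta$ by
$\Theta_k$ in $\int(G-u(X))\Theta\,d\mu$ causes three errors. The complement of
$U^k$ contributes $O(h^{-1/2})$. The change in $G$ along the orbit contributes
$O(N\lambda h^{1/2}/L)$, which is negligible because $\cE\ge c\lambda h^{3/2}$.
The change in $u$ is at most $u^*(X_0)\sum_{i<k}|\Delta_i|$.
By~\eqref{eq-max} and~\eqref{eq-double}, it contributes
$O(h^{-1/4}\cE^{1/2}NL^{-1/4}\ln h)$, which is also negligible.

So we may replace $\Theta$ by $\bar\Theta=N^{-1}\sum_{k<N}\Theta_k$. This
function is supported in $\{X\in\cR_2\}$. It is constant on partition elements,
apart from those whose clock was reset in the last $N$ steps, and these are
negligible since $N_0\ge b^{10}$. So we may also replace $G$ by $V$.
By~\eqref{eq-tail} for the diagonal terms and~\eqref{eq-double} for the others,
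\[
\|\bar\Theta\|_2^2\le Ch^{-1/2}\bigl(N^{-1}\ln h+L^{-1/4}\ln h\bigr)
\le Ch^{-1/2}(\ln h)^{-3}.
\]
Lemma~\ref{lem-poinc} now shows that $\int(G-u(X))\Theta\,d\mu$ is negligible.

\vspace{-1ex}
\paragraph{The main term.} It remains to evaluate
$\int u(X)(\Theta^s+\Theta)\,d\mu$. Pairing each flight with its reverse, this
equals
\[
\sum_{j\in\cR_1}\nabla u(j)\int_{U_j}\bigl(\psi(X_1)-\psi(X_0)\bigr)\,d\mu .
\]
On $U_j$, the integrand is $\nabla\psi(j)\Delta_0+O(\Delta_0^2/h^2)$. By
Lemma~\ref{lem-sigma}, the integral is
$\sigma\sqrt j\,\nabla\psi(j)\ln h+O(h^{-1/2})$. The sum of the errors is
negligible by Corollary~\ref{cor-grad}. Summation by parts gives the stated
formula with $u$ in place of $\bar G$. Finally, Lemma~\ref{lem-poinc} and
Jensen's inequality imply that
\begin{align} \label{eq-uG}
\sum_{z\in\cR_2}\sqrt z\,|u(z)-\bar G(z)|^2\le C(\ln h)^3\cE_h,
\end{align}
so the substitution of $\bar G$ for $u$ is negligible too.
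\end{pfof}

\section{Proof of the main results}
\label{sec-proofs}

\subsection{Recurrence}

Define $G_n$ to be $0$ above the slab and $1$ below it. On $\Omega$, put
$G_n=(1-k/n)^+$ if the orbit first leaves the slab at time $k$ and does so at
the bottom, and put $G_n=0$ otherwise. Then $G_n$ is admissible with
$\lambda=1/n$.

Almost every orbit that enters $\Omega$ leaves again, and the integral of the
sojourn time over the entering points is at most $\mu(\Omega)$. It follows that
\begin{align} \label{eq-Gn}
\cE\le2F(a,b)+2\mu(\Omega)/n.
\end{align}
If $f$ vanishes for large $x$, then by invariance
\begin{align} \label{eq-Gnflux}
-\int G_n\,\partial\psi\,d\mu=f(0)\int_{\{X<a\}}G_n\circ T\,d\mu
+\int_\Omega\psi(X)(G_n\circ T-G_n)\,d\mu .
\end{align}
Let $\pi(z)$ be the $\mu_z$-probability of leaving the slab at the bottom.
Letting $n\to\infty$ in Theorem~\ref{thm-fick}, we obtain, with $F=F(a,b)$,
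\begin{align} \label{eq-F}
f(0)F=\frac{\sigma\ln h}{h^{3/2}}\sum_z\pi(z)\cA f(z/h)
+O\bigl(h^{-1/4}(F+h^{-1/2})^{1/2}(\ln\ln h)^2\bigr).
\end{align}

\begin{pfof}{Theorem~\ref{thm-rec}}
Apply~\eqref{eq-F} to the slab $[h,2h]$ with $f(0)=1$. The main term is
$O(h^{-1/2}\ln h)$, so $F(h,2h)=O(h^{-1/2}\ln h)$.

Fix $z_0\ge0$. The set $U=\{X\le z_0\}$ has finite measure. Let $U'$ consist of
the points of $U$ that never return to $U$. Those with bounded orbits form a
null set, because the forward images of $U'$ are disjoint. Each of the others
crosses $[h,2h]$, for every $h>z_0$. Sending it to the start of its first
crossing defines an injective map that is piecewise a power of $T$. Hence
$\mu(U')\le F(h,2h)\to0$.

So the first return map to $U$ is defined almost everywhere, and Poincar\'e's
recurrence theorem applies to it. As $z_0$ is arbitrary, $T$ is conservative,
and so is its suspension, which is the flow.
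\end{pfof}

The same argument gives $F(x_1h,x_2h)=O(h^{-1/2}\ln h)$ for fixed $0<x_1<x_2$.
Also $F(a,h)\le F(h/2,h)$ when $a\le h/2$, since every crossing of the larger
slab contains a crossing of the smaller one.

\subsection{The diffusion limit}
\label{sec-limit}

Assume that $\sigma>0$. We first use the number of collisions as time. Put
\[
n_h=\frac{h^2}{\ln h},\qquad
\cB f=\frac{\sigma}{2|\partial Q|}\,x^{-1/2}\cA f
=\frac{\sigma}{2|\partial Q|}\Bigl(f''+\frac{f'}{2x}\Bigr).
\]
We treat two Markov chains $p_t$ together. Below, $X_t$ is the row of $p_t$,
and $\E$ denotes the integral with respect to the stationary $\sigma$-finite
law.
\begin{itemize}
\item[(I)] The deterministic motion, with stationary measure $\mu$. The slab is
$[x_1h,x_2h]$, and $\zeta$ is the first exit time.
\item[(II)] The relaunched motion on $Y\cup\{X\ge a\}$, with the row recorded as
$0$ on $Y$. The set $Y'=\{X_1<a\le X_0\}$ has the same measure as $Y$, so the
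restriction of $\mu$ is stationary. Here $x_1=0$, the slab is $[a,x_2h]$, and
$\zeta$ is the first time that $X_t>x_2h$.
\end{itemize}

\begin{lemma} \label{lem-mart}
Fix $s_0>0$ and $f\in C_c^\infty(x_1,x_2)$. Let $0\le t_1\le t_2\le s_0n_h$. Let
$\Psi$ be a function of $X_0,\dots,X_{t_1}$ with $|\Psi|\le1$ that vanishes
unless $X_0$ is in the slab. Then, uniformly in $t_1$, $t_2$ and $\Psi$,
\[
\E\Bigl[\Psi\sum_{t_1\le t<t_2\wedge\zeta}\bigl(\psi(X_{t+1})-\psi(X_t)
-n_h^{-1}\cB f(X_t/h)\bigr)\Bigr]=o(h^{3/2}).
\]
\end{lemma}

\begin{proof}
Define
\[
H(p)=n_h^{-1}\sum_{t_1\le t<t_2}\E\bigl[\Psi1_{\{t<\zeta\}}\bigm|p_t=p\bigr].
\]
This vanishes below the slab, and in case (I) also above it. In case (II), the
predecessor of a point of $Y$ is an independent sample from $\mu(\,\cdot\,|Y')$.
So $H$ takes a constant value $H_0$ on $Y$, and $H_0$ is within $O(1/n_h)$ of
the mean of $H$ over $Y'$. We extend $H$ by $H_0$ to all of $\{X<a\}$. In case
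(I), put $H_0=0$.

On $\Omega$, the function $H$ depends only on finitely many past rows in the
slab and on the side of entry. The sum telescopes to give
$|H-H\circ T^{-1}|\le C/n_h$ on $\Omega$. Thus a constant multiple of
$G=H\circ\iota$ is admissible, with $\lambda=O(1/n_h)$.

Next we bound the energy. Integrating $H^2-H^2\circ T^{-1}$ over $\Omega$ gives
\[
\int_{\Omega\setminus T^{-1}\Omega}H^2\,d\mu\le H_0^2\mu(Y)+C\mu(\Omega)/n_h .
\]
In case (II), we also have
$\int_{Y'}|H-H_0|^2\,d\mu=\int_{Y'}H^2\,d\mu-H_0^2\mu(Y)+O(1/n_h)$. So in both
cases the steps that leave $\Omega$ contribute $O(\mu(\Omega)/n_h)$. The flights
that jump over the slab contribute at most a constant times the flux. Hence
$\cE=O(h^{-1/2}\ln h)$.

Theorem~\ref{thm-fick} now gives
\[
\int H\bigl(\psi\circ X\circ T-\psi\circ X\bigr)\,d\mu
=n_h^{-1}\int H\,\cB f(X/h)\,d\mu+o(h^{-1/2}\ln h).
\]
Multiplying by $n_h$ proves the lemma.
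\end{proof}

Let $F_t(a,b)$ be the measure of the points that cross in at most $t$ steps.

\begin{lemma} \label{lem-fast}
For fixed $0<x_1<x_2$, there is $C$ such that for all $s\in(0,1)$,
\[
\limsup_{h\to\infty}\,\frac{h^{1/2}}{\ln h}\,F_{sn_h}(x_1h,x_2h)\le Cs.
\]
\end{lemma}

\begin{proof}
Choose $f$ decreasing from $1$ to $0$, with $I\subset(x_1,x_2)$, and let
$n=\lceil2sn_h\rceil$. Both terms on the right of~\eqref{eq-Gnflux} are
nonnegative, and the first is at least $\frac12F_{sn_h}$. By~\eqref{eq-Gn},
$\cE\le C_sh^{-1/2}\ln h$, so the error in Theorem~\ref{thm-fick} is
$o(h^{-1/2}\ln h)$.

For the main term, $\bar G_n(z)\le\mu_z(\zeta\le n)$. Apply
Lemma~\ref{lem-mart} in case (I), with $t_1=0$, $t_2=n$,
$\Psi=1_{\{X_0\in hI\}}$, and a test function between $0$ and $1$ that equals
$1$ on $I$. It gives $h^{-1}\sum_{z\in hI}\mu_z(\zeta\le n)\le Cs+o(1)$, as
required.
\end{proof}

Now start either chain with law proportional to $\chi(X/h)\,d\mu$, where $\chi$
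is continuous with compact support in $(0,\infty)$. This law is at most
$Ch^{-3/2}$ times the stationary one. Let $\xi_h(s)=X_{[sn_h]}/h$.

\vspace{-1ex}
\paragraph{Tightness.} Fix a time $s_0$. By stationarity, the probability of
crossing $[x_2h/2,x_2h]$ within $s_0n_h$ steps is asymptotically
$O(s_0x_2^{-1/2})$. So $\xi_h$ is bounded in probability on $[0,s_0]$.

An oscillation of $\xi_h$ by more than $3\eps$ within time $s$ contains a
crossing of some slab $[i\eps h,(i+1)\eps h]$, $i\ge1$, in at most $sn_h+1$
steps. By stationarity, reversibility and Lemma~\ref{lem-fast}, the probability
of this is asymptotically $O(s_0s)$ for each $i$. Hence $\xi_h$ is tight, and
its limit points $\xi$ are continuous.

\vspace{-1ex}
\paragraph{Identification of the limit.} In case (I), Lemma~\ref{lem-mart} shows
that $\xi$ solves the martingale problem for $\cB$ until it leaves any given
compact subinterval of $(0,\infty)$. This determines its law up to that time.

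In case (II), let $x_2\to\infty$. Then $f(\xi(s))-\int_0^s\cB f(\xi)$ is a local
martingale for every smooth $f$ that is constant near $0$. The law of $\xi(s)$
is bounded by $C\sqrt x\,dx$, so $\xi$ spends no time at $0$. If $f$ is a smooth
function of $x^2$ and we cut off $f'$ near $0$, then $\cB f$ stays locally
bounded and converges pointwise on $(0,\infty)$. So the martingale property
extends to such $f$. Hence, up to a constant time scale, $\xi^2$ solves the
martingale problem for the squared Bessel process of dimension $3/2$. This
problem is well posed~\cite[Chapter~XI]{RY99}.

\vspace{-1ex}
\paragraph{Physical time.} Let $\bar\ell=\pi|Q|/|\partial Q|$ be the mean free
path without force. Let $\phi$ be continuous with compact support in
$(0,\infty)$, and put $\Xi=(\tau-\bar\ell X^{-1/2})\phi(X/h)$. By~\eqref{eq-tail},
$v\tau$ is uniformly integrable on the rows. For fixed $m$, the first $m$ steps
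converge to those without force as $h\to\infty$. So the $L^1$ ergodic theorem
on the torus gives
\[
\lim_{m\to\infty}\limsup_{h\to\infty}\frac1{mh}\,
\E\Bigl|\sum_{i<m}\Xi(p_i)\Bigr|=0.
\]
Split time into blocks of length $m$ and use stationarity. It follows that the
partial sums of $\Xi(p_t)$ up to $s_0n_h$ are uniformly $o(t_h)$ in probability.

In case (II), we must also bound the time spent near the top. Since
$\int_{M_z}\tau\,d\mu\le C$, the flights from rows $a\le z\le\eps h$ take
expected time $O(s_0\eps t_h)$. Before $\zeta$, the flights from $Y$ have
duration $O(\sqrt h)$, and their expected number is $O(\sqrt h)$. Also
$\int_0^{s_0}\xi^{-1/2}1_{\{\xi\le\eps\}}$ has mean $O(s_0\eps)$.

Therefore the time of collision number $[sn_h]$, divided by $t_h$, converges
jointly with $\xi_h$ to $\bar\ell\int_0^s\xi^{-1/2}$. In case (I), this holds
until $\xi$ reaches a given positive level. The limit is continuous and strictly
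increasing, and the time change turns $\cB$ into
$\bar\ell^{-1}\sqrt x\,\cB=D\cA$. By Lemma~\ref{lem-long}, the depth during a
flight stays within $O(1)$ of the interval spanned by its two rows.

\begin{pfof}{Theorem~\ref{thm-diff}}
This is case (I) of the above. Stopping at $\eps$ is almost surely a continuous
operation, since $Z$ is a regular diffusion near $\eps$.
\end{pfof}

In case (II), we have shown that $x(st_h)/h$ converges to the reflecting
diffusion $Z$ for the initial laws considered here.

\subsection{Balls launched from the top}

Write $\pi_h$ for the exit probability $\pi$ associated with the slab $[a,h]$,
where $a\ge a_0$ is fixed.

\begin{lemma} \label{lem-exit}
As $h\to\infty$, the functions $x\mapsto\pi_h([hx])$ converge to $\sqrt x$
weak-$*$ in $L^\infty(0,1)$.
\end{lemma}

\begin{proof}
Let $\pi_\infty$ be a limit point. By~\eqref{eq-F},
$\int\pi_\infty\cA f\,dx=0$ for all $f\in C_c^\infty(0,1)$. So
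$\pi_\infty=c_1+c_2\sqrt x$. The function $\sqrt x$ is a scale function for $Z$,
so Theorem~\ref{thm-diff} gives
$\pi_\infty\ge(\sqrt x-\sqrt\eps)/(1-\sqrt\eps)$ on $(\eps,1)$. Hence
$c_1+c_2=1$, and it remains to show that $c_1=0$.

Let $\beta\ge0$ be smooth, supported in $[1,2]$, with integral $1$. Define
\[
\Pi(y)=y^{-1}\sum_z\beta(z/y)\pi_h(z).
\]
There is a function $f$, vanishing for large $x$ and with $I=[1,4]$, such that
$\cA f=\beta(x)-\frac12\beta(x/2)$. Apply~\eqref{eq-F} at scale $y$ in place of
$h$, and recall that $F(a,h)=O(h^{-1/2}\ln h)$. For
$h(\ln h)^{-10}\le y\le h/8$, we obtain
\[
|\Pi(y)-\Pi(2y)|\le C(y/h)^{1/2}+C(\ln\ln h)^2(\ln h)^{-1/2}.
\]
For $G_n$ with $n$ large, we have $u(a-1)=0$. Corollary~\ref{cor-grad}
and~\eqref{eq-Gn} give $u(z)^2\le C(z/h)^{1/2}\ln h$. Together
with~\eqref{eq-uG}, this shows that $\Pi(y)\to0$ when $y$ is of order
$h(\ln h)^{-10}$. Summing over $O(\ln\ln h)$ dyadic scales yields
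$\Pi(\eps h)\le C\sqrt\eps+o(1)$. So $c_1=0$.
\end{proof}

\begin{pfof}{Theorem~\ref{thm-top}}
(a) Apply~\eqref{eq-F} to the slab $[a,h]$ with $f(0)=1$ and $I\subset(0,1)$. By
Lemma~\ref{lem-exit},
\[
\frac{h^{1/2}}{\ln h}\,F(a,h)\to\sigma\int\sqrt x\,\cA f\,dx
=-\frac\sigma2\int f'\,dx=\frac\sigma2 .
\]

\noindent(b) Start chain (II) as in Subsection~\ref{sec-limit}, with $\chi$
supported in $[\eps^2,2\eps^2]$. By Lemma~\ref{lem-exit}, the probability of
passing row $\eps h$ before the first relaunch is asymptotically at most
$\sqrt{2\eps}$. By scaling, $Z$ reaches $2\eps$ before time $\eps$ with
probability tending to $1$ as $\eps\to0$. So, with probability close to $1$, the
first relaunch occurs before time $\eps t_h$.

From the first relaunch onwards, the motion is an independent copy of the
relaunched motion. Thus the relaunched motion agrees, outside an event of small
probability, with a small time shift of a process converging to $Z$ with
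$Z(0)\le2\eps^2$. Since $Z$ is continuous and depends continuously in law on its
starting point, letting $\eps\to0$ proves the weak convergence.

Finally, if $Z(0)=0$, then $4Z(1)^{3/2}/(9D)$ has the Gamma distribution with
parameter $2/3$. For $t=t_h$, we have $h^{3/2}\sim\frac23t\ln t$. Hence
$v(t)^3/(\frac32Dt\ln t)$ converges to this Gamma distribution. As $g=\frac12$,
this is~\eqref{eq-speed}. The formula for general $g$ follows by a change of
units.
\end{pfof}

\begin{thebibliography}{99}

\bibitem{BBM19}
P.~B\'alint, O.~Butterley and I.~Melbourne. Polynomial decay of correlations for
flows, including Lorentz gas examples. \emph{Comm. Math. Phys.} \textbf{368}
(2019) 55--111.

\bibitem{Bleher92}
P.~M. Bleher. Statistical properties of two-dimensional periodic Lorentz gas
with infinite horizon. \emph{J. Statist. Phys.} \textbf{66} (1992) 315--373.

\bibitem{BSC91}
L.~A. Bunimovich, Ya.~G. Sinai and N.~I. Chernov. Statistical properties of
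two-dimensional hyperbolic billiards. \emph{Russian Math. Surveys} \textbf{46}
(1991) 47--106.

\bibitem{Chernov99}
N.~Chernov. Decay of correlations and dispersing billiards. \emph{J. Statist.
Phys.} \textbf{94} (1999) 513--556.

\bibitem{CD09a}
N.~Chernov and D.~Dolgopyat. The Galton board: limit theorems and recurrence.
\emph{J. Amer. Math. Soc.} \textbf{22} (2009) 821--858.

\bibitem{CD09b}
N.~Chernov and D.~Dolgopyat. Anomalous current in periodic Lorentz gases with
infinite horizon. \emph{Russian Math. Surveys} \textbf{64} (2009) 651--699.

\bibitem{CD10}
N.~Chernov and D.~Dolgopyat. Lorentz gas with thermostatted walls. \emph{Ann.
Henri Poincar\'e} \textbf{11} (2010) 1117--1169.

\bibitem{CM06}
N.~Chernov and R.~Markarian. \emph{Chaotic Billiards}. Math. Surveys and
Monographs \textbf{127}, Amer. Math. Soc., 2006.

\bibitem{Dettmann14}
C.~P. Dettmann. Diffusion in the Lorentz gas. \emph{Commun. Theor. Phys.}
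\textbf{62} (2014) 521--540.

\bibitem{GPV88}
M.~Z. Guo, G.~C. Papanicolaou and S.~R.~S. Varadhan. Nonlinear diffusion limit
for a system with nearest neighbor interactions. \emph{Comm. Math. Phys.}
\textbf{118} (1988) 31--59.

\bibitem{KV86}
C.~Kipnis and S.~R.~S. Varadhan. Central limit theorem for additive functionals
of reversible Markov processes and applications to simple exclusions.
\emph{Comm. Math. Phys.} \textbf{104} (1986) 1--19.

\bibitem{KR97}
P.~L. Krapivsky and S.~Redner. Slowly divergent drift in the field-driven
Lorentz gas. \emph{Phys. Rev. E} \textbf{56} (1997) 3822--3830.

\bibitem{M09}
I.~Melbourne. Decay of correlations for slowly mixing flows. \emph{Proc. London
Math. Soc.} \textbf{98} (2009) 163--190.

\bibitem{RY99}
D.~Revuz and M.~Yor. \emph{Continuous Martingales and Brownian Motion}. Third
edition, Springer, Berlin, 1999.

\bibitem{SV07}
D.~Sz\'asz and T.~Varj\'u. Limit laws and recurrence for the planar Lorentz
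process with infinite horizon. \emph{J. Statist. Phys.} \textbf{129} (2007)
59--80.

\end{thebibliography}
\end{document}
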